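\documentclass[11pt]{article}
\usepackage{amssymb,amsmath}

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}

\def\R{\mathbb R}
\def\E{\mathrm E}
\def\P{\mathrm P}
\def\Var{\mathrm{Var}}
\def\Cov{\mathrm{Cov}}
\def\tr{\mathrm{tr}}
\def\dd{\mathsf d}
\def\M{\mathcal M}
\def\F{\mathcal F}
\def\e{\varepsilon}
\def\bt{\mathbf t}
\def\bs{\mathbf s}
\def\fin{\hfill$\Box$\medskip}

\begin{document}

\title{A dimension-free limit law for the distribution of the maximum of a stationary Gaussian field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

AMS subject classification: Primary 60G70 Secondary 60G15, 60G60, 82B44

\emph{Short Title:} Dimension-free Law of the Maximum.

\emph{Key words and phrases:} Gaussian fields, Density of the Maximum, Gumbel Law, Berman Condition, Superconcentration, Spin Glasses.

\begin{abstract}
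We consider the maximum $M$ of a stationary Gaussian field with unit variance on a compact homogeneous space, at the levels where its distribution is concentrated. The dimension is arbitrary and the paths are only assumed to be continuous.

Suppose that the covariance has a positive definite root of high enough order and satisfies a condition of Berman type. We prove that, as $m=\E(M)\to\infty$, the variance of $M$ has order $m^{-2}$ and its normalized density converges uniformly to the Gumbel density. For an infinitely divisible covariance $r$, it suffices that the average of $\exp(c\,m^2r^\alpha)$ be bounded for some $\alpha<1$. The statement is false for $\alpha=1$.

The result covers fields whose maximum is not located by the Rice formula. For instance, it gives Gumbel fluctuations for the ground state energy of every even spherical mixed spin glass without field or quadratic term, however replica symmetry is broken.

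The main tool is a comparison between the field conditioned on the position of its maximum and the unconditioned field.
\end{abstract}

\section{Introduction and notations}

Let $\mathcal X=\{X(t):t\in S\}$ be a centered Gaussian field with variance one and covariance $r$. We write $M$ for its maximum, $p_M$ for the density of $M$, and $m:=\E(M)$.\medskip

For a smooth field, Aza\"{\i}s and Wschebor \cite{AW} expressed $p_M(x)$ exactly, as a Rice integral over the position of the maximum. The expression is implicit, since the integrand contains the indicator of $\{M\le x\}$. Replacing this indicator by a local condition gives a first moment bound. Like the Euler characteristic approximation \cite{TTA}, that bound is very accurate for a given field as $x\to+\infty$. At the levels where $M$ actually lies, the indicator cannot be discarded.\medskip

These levels are well understood when the domain grows in a fixed dimension. Berman \cite{berman} proved that the maximum of a stationary sequence has a Gumbel limit if $r(n)\log n\to0$, and Mittal and Ylvisaker \cite{MY} showed that this rate is critical. For processes and fields see Pickands \cite{pickands} and Piterbarg \cite{piter}. The proofs evaluate the probability of an exceedance in one cell, from the local behaviour of $r$, and show that distant cells are almost independent.

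In high dimension this scheme breaks down. The level at which the expected number of local maxima falls below one may differ from $m$ already at the leading order \cite{ABA}. In general one knows that $c(1+m)^{-2}\le\Var(M)\le1$ (Ding, Eldan and Zhai \cite{DEZ}), and improving the upper bound is the subject of the theory of superconcentration \cite{chatterjee}. On the sphere, Subag and Zeitouni \cite{SZ} obtained the Gumbel law for $r(s,t)=\langle s,t\rangle^p$, $p\ge3$, from the first two Rice moments. For even mixtures of such covariances, Chen and Sen \cite{CS} proved that $\Var(M)\to0$. Lacroix-A-Chez-Toine, Fyodorov and Le Doussal \cite{LFL} suggested, on the basis of replica computations, that the Gumbel law may extend beyond the pure case. A recent account of the known fluctuation results is in \cite{CGKLM}.\medskip

This paper proves a limit theorem in which neither the dimension nor the local behaviour of $r$ appears. The field is stationary on a compact homogeneous space with invariant probability $\sigma$. The statement is simplest when $r$ is \emph{infinitely divisible}, that is, when $r^\theta$ is a covariance for every $\theta>0$. Suppose that, along a sequence of such fields, $m\to\infty$ and
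\begin{equation}\label{berman}
\int_S\exp\big(c\,m^2\,r(s,t)^\alpha\big)\,\sigma(dt)\le C
\end{equation}
for some fixed $0<\alpha<1$ and $c,C>0$. Then (Corollary \ref{cberman})
\begin{equation}\label{main}
\Var(M)\asymp m^{-2},\qquad
\sup_{x\in\R}\big|\,b\,p_M(a+bx)-e^{-x}\exp(-e^{-x})\big|\to0,
\end{equation}
where $b:=\sqrt{6\Var(M)}/\pi$, $a:=m-\gamma_Eb$ and $\gamma_E$ is Euler's constant. In the classical setting $m^2\sim2\log n$, so (\ref{berman}) is a condition of Berman type. Our main result, Theorem \ref{tmain}, proves (\ref{main}) for a larger class of covariances, which includes the spherical mixtures mentioned in the abstract. The proof has three parts.\medskip

{\bf First}, we bound the conditional probability which makes the formula of \cite{AW} implicit. Given the position and the height of the maximum, the field far from that position is dominated, up to a small error, by an unconditioned copy (Theorem \ref{tdom}). The proof combines Slepian's inequality with a variant of the regression on $(X(t),X'(t))$ used in \cite{AW}.\medskip

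{\bf Second}, we show that a perturbation of size $1/m$ suffices to move the maximum to an almost uncorrelated point. This gives the order of the variance (Theorem \ref{tvar}). Here we use two ideas from the study of algorithmic hardness: the overlap gap along a path of correlated fields \cite{GS,CGPR}, and the positivity argument of Huang and Sellke \cite{HS} for reversible chains.\medskip

{\bf Third}, we prove that the highest points form almost uncorrelated clusters (Theorem \ref{tclus}), and that the heights of the clusters form a Poisson process with exponential intensity. The use of a shift of the field to exclude a configuration of three points is reminiscent of Panchenko's proof of ultrametricity \cite{panchenko}. Studying extremes through a small independent perturbation goes back to Biskup and Louidor \cite{BL} and to \cite{SZ}.\medskip

The method does not compute $m$, does not show that $m^2\Var(M)$ converges, and gives no rate. It also does not contain Berman's theorem, which requires no root of $r$. In our generality some such requirement is unavoidable, as the examples will show.\medskip

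Section 2 collects the inequalities that we use. Sections 3, 4 and 5 contain Theorems \ref{tdom}, \ref{tvar} and \ref{tclus}. The limit law is proved in Section 6, and Section 7 gives examples and counterexamples.

\subsection*{Assumptions and notations}

We put $\|Y\|_\psi:=\inf\{c>0:\E\exp(Y^2/c^2)\le2\}$ and $\dd(s,t):=(2-2r(s,t))^{1/2}$.
\begin{itemize}
\item[A1]: $S$ is a compact metric space on which a compact group $G$ acts continuously and transitively. We denote by $\bt$ a random point, independent of the field, whose law $\sigma$ is $G$-invariant.
\item[A2]: $\mathcal X$ has continuous paths and $r(s,t)=\xi(\rho(s,t))$. Here $\rho$ is a continuous $G$-invariant covariance with $\rho(t,t)=1$, and $\xi(x)=\sum_{j\ge p}a_jx^j$ is a polynomial which is convex on $[-1,1]$, with $a_j\ge0$, $\xi(1)=1$, $a_p>0$ and $p\ge4$ even.
\item[A3]: There are $\gamma\in[1,\frac{p-1}2)$ and $K<\infty$ such that, for all $s,s'\in S$,
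$$
\big\|\,|\rho(s,\bt)|^\gamma\big\|_\psi\le\frac Km,\qquad
\big\|\,|\rho(s,\bt)|^\gamma-|\rho(s',\bt)|^\gamma\big\|_\psi\le\frac Km\,\dd(s,s').
$$
\end{itemize}
Throughout we consider a sequence of fields satisfying A1--A3 with the same $\xi,\gamma,K$, and such that $m\to\infty$. The space, the group and $\rho$ may vary freely. The index of the sequence is omitted, and limits refer to it unless otherwise stated. The constants $c,C$ depend only on $\xi,\gamma,K$.

We represent the points of $S$ by unit vectors of a Hilbert space, so that $\rho(s,t)=\langle s,t\rangle$. We call $|\rho(s,t)|$ the \emph{overlap} of $s$ and $t$. By A2, $0\le r\le\rho^4$. Hence
\begin{equation}\label{lip}
\big||\rho(s,t)|-|\rho(s',t)|\big|\le\min_\pm\|s\pm s'\|\le\dd(s,s').
\end{equation}

\subsection*{Some remarks on the hypotheses}

The polynomial $\xi$ is convex if it has only even terms. Two simple conditions imply A3.

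\begin{lem}\label{lhyp}
Under A1 and A2, each of the following implies A3, with $K$ depending only on the constants involved.
\begin{itemize}
\item[(a)] $\E\exp(c\,m^2|\rho(s,\bt)|^{2\theta})\le C$ for some $0<\theta<(p-3)/2$.
\item[(b)] $\|\langle v,\bt\rangle\|_\psi\le C\|v\|/m$ for every vector $v$.
\end{itemize}
\end{lem}

\subsubsection*{Proof}
In case (a), $\|\,|\rho(s,\bt)|^\theta\|_\psi\le C'/m$. Take $\gamma=\theta+1$, and use (\ref{lip}) and $|x^\gamma-y^\gamma|\le\gamma(x^\theta+y^\theta)|x-y|$ for $x,y\ge0$. In case (b), take $\gamma=1$ and $v=s$ or $v=s\pm s'$.\fin

\section{Gaussian inequalities and log-concavity}

Besides Gaussian concentration and Sudakov's minoration, we use the following known results. Here $g$ is a standard Gaussian vector.
\begin{itemize}
\item[G1] (Slepian \cite{slepian}). If $(Y,Y')$ is Gaussian and $\Cov(Y_i,Y'_j)\ge0$ for all $i,j$, then $\P\{Y\le h,Y'\le h'\}\ge\P\{Y\le h\}\P\{Y'\le h'\}$. Inequalities between vectors are coordinatewise.
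\item[G2] (Cameron--Martin and Cauchy--Schwarz). For a vector valued function $f$, $\|\E f(g+v)\|\le e^{\|v\|^2/2}(\E\|f(g)\|^2)^{1/2}$.
\item[G3] (Talagrand's comparison, \cite[Sections 8.5--8.6]{vershynin}). Let $Y$ be a centered Gaussian process whose canonical distance is bounded by $\Delta$. If $\|U_i-U_j\|_\psi\le\|Y_i-Y_j\|_2$ for all $i,j$, then $\sup_{i,j}|U_i-U_j|\le C\,\E(\sup Y)+Z$ with $\|Z\|_\psi\le C\Delta$.
\item[G4] (Harg\'e \cite{harge}). Let $B$ be a convex set of positive probability and $\bar g=\E(g\,|\,g\in B)$. For every convex function $\Psi$, $\E(\Psi(g)\,|\,g\in B)\le\E\Psi(g+\bar g)$.
\item[G5] (Chernozhukov, Chetverikov and Kato \cite{CCK}). If the $Y_i$ are jointly Gaussian, centered and of variance one, then $\P\{|\max Y_i-x|\le\delta\}\le4\delta(\E\max Y_i+1)$.
\item[G6] A Gaussian measure on a separable Banach space, multiplied by a continuous log-concave density, is log-concave. Linear images and weak limits of log-concave measures are log-concave \cite{borell}. On the line, a tight family of log-concave laws has bounded variances. If log-concave densities converge in law to a continuous density, they converge uniformly and their moments converge \cite{CuS}.
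\end{itemize}

For $\beta>0$, let $\bt_\beta$ be a point drawn, given the field, with density proportional to $e^{\beta X}$ with respect to $\sigma$. Since $\sigma$ has full support, $X(\bt_\beta)\to M$ in probability as $\beta\to\infty$.

\begin{lem}\label{llc}
The law of $M$ is log-concave. For all $\beta,\e,z$, so is the function
$$
x\mapsto\P\big\{X(\bt_\beta)>x,\ X(s)\le z\mbox{ whenever }|\rho(s,\bt_\beta)|\le\e\big\}.
$$
\end{lem}

\subsubsection*{Proof}
Fix $t\in S$. By invariance, we may replace $\bt_\beta$ by $t$ if we multiply the law of the field by $e^{\beta X(t)}/\int e^{\beta X}d\sigma$. This density is log-concave. The event in the statement becomes the section at $x$ of a convex set of pairs $(X,x)$, which proves the second assertion. Also, $X(\bt_\beta)$ has the law of a linear image of a log-concave measure. Let $\beta\to\infty$.\fin

\section{The field conditioned on the position of its maximum}

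We change the scale by putting
$$
N:=m^2,\qquad H:=mX,
$$
so that the fluctuations we are looking for have order one. By continuity and Gaussian concentration, we can choose a finite set $T\subset S$ and a map $\pi:S\to T$ such that
\begin{equation}\label{net}
\sup_s\dd(s,\pi s)\le1/m,\qquad\big\|\sup_s|H(s)-H(\pi s)|\big\|_\psi\le1/m,
\end{equation}
and distinct points of $T$ are at positive $\dd$-distance. We work on $T$ with the following notations:
\begin{itemize}
\item $\M:=\max_TH$ has distribution function $\F$ and is attained at an a.s. unique point $t^*$. We have $\E(\M)=N-o(1)$ and $\|\M-N\|_\psi\le Cm$. By G5, $\F$ is Lipschitz with a universal constant.
\item $D(s):=\M-H(s)$ is the \emph{depth} of $s$, and $T_y:=\{s\in T:D(s)\le y\}$.
\item $V_\e(t):=\{s\in T:|\rho(s,t)|\le\e\}$. By A3 and (\ref{net}), it is non-empty for large $m$.
\item We realize the field on $T$ as
$$
H(s)=m\langle g,\Phi(s)\rangle,\qquad\Phi(s):=(\sqrt{a_j}\,s^{\otimes j})_j,
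$$
where $g=(g_j)_j$ is a finite-dimensional standard Gaussian vector.
\item $(g^u)_{u\ge0}$ is the stationary Ornstein--Uhlenbeck process, with correlation $e^{-u}$. The corresponding objects are $H^u,\M^u,t^u$.
\item $\Gamma:=\max_j\max_{s_1,\dots,s_j\in T}|\langle g_j,s_1\otimes\dots\otimes s_j\rangle|$.
\end{itemize}
Apply G3 to the absolute values in the last line, using (\ref{lip}) and comparing with $X_1(s_1)+\dots+X_j(s_j)$ for independent copies $X_i$. Together with concentration, this gives
\begin{equation}\label{gamma}
\E(\Gamma^2)\le CN,\qquad\P\{\Gamma>C_0m\}\le e^{-N}.
\end{equation}
Since $H^0-e^{-u}H^u$ is independent of $H^u$, we also have
\begin{equation}\label{depth}
\E\big(\M^0-H^0(t^{k/N})\big)=(1-e^{-k/N})\E(\M)\le k,\qquad\E|\M^0-\M^{k/N}|\le2k.
\end{equation}

The next lemma says that the set of points of small depth is small.

\begin{lem}\label{lsmall}
Let $U$ be a continuous process, independent of $H$, such that $\|U(s)\|_\psi\le1$ and $\|U(s)-U(s')\|_\psi\le\dd(s,s')$. There is a variable $Z$ with $\|Z\|_\psi\le C$ such that
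$$
|U(s)|\le C\sqrt{D(s)}+Z\quad\mbox{for all }s\in T.
$$
The same holds on $S$, with $D(s)=\max_SH-H(s)$.
\end{lem}

\subsubsection*{Proof}
Let $\widetilde X$ be an independent copy of $X$. For $y\ge1$ put $w(y):=\E(\max_{D\le y}\widetilde X\,|\,H)$. Define $H_v:=H\cos v+m\widetilde X\sin v$ and $\theta:=\arctan(\sqrt y/m)$. On a finite set,
$$
\max H_\theta-\max H=\int_0^\theta\frac{\partial H_v}{\partial v}(\mathrm{argmax}\,H_v)\,dv .
$$
The integrand is $\mathcal N(0,N)$, because $\partial H_v/\partial v$ is independent of $H_v$ (this is the argument of Maurey and Pisier). So $\|\max H_\theta-\max H\|_\psi\le C\sqrt y$, and this extends to $S$ by approximation.

Now $H+\sqrt y\,\widetilde X=(1+y/N)^{1/2}H_\theta$, and $(1+y/N)^{1/2}-1\le\min(y/2N,\sqrt y/m)$. By the concentration of $\max H_\theta$,
$$
\sqrt y\,w(y)-y\le\E\big(\max(H+\sqrt y\,\widetilde X)\,|\,H\big)-\max H\le y/2+\sqrt y\,Z_y,
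$$
with $\|Z_y\|_\psi\le C$. That is,
\begin{equation}\label{width}
w(y)\le\tfrac32\sqrt y+Z_y.
\end{equation}
Applying G3 conditionally on $H$, we get $\max_{D\le y}|U|\le C\sqrt y+Z'_y$ with $\|Z'_y\|_\psi\le C$. A union bound shows that $\sup_{i\ge0}(Z'_{4^i}-2^i)^+$ has a bounded $\psi$-norm. For given $s$, use the smallest $i\ge0$ such that $4^i\ge D(s)$.\fin

Apply the lemma on $S$ to $U(s)=m|\rho(s,\bt)|^\gamma/K$. For a suitable $c_0>0$, the variable $\max_S[H+c_0N|\rho(\cdot,\bt)|^{2\gamma}]-\max_SH$ has an exponential tail. By A1, its law does not change when $\bt$ is replaced by a fixed point. In view of (\ref{net}), for each $t\in T$ there is $\zeta_t\ge0$ such that
\begin{equation}\label{spike}
H(s)+c_0N|\rho(s,t)|^{2\gamma}\le\M+\zeta_t\quad(s\in T),\qquad\P\{\zeta_t>y\}\le Ce^{-cy}.
\end{equation}

\begin{theo}\label{tdom}
There is a constant $C_1$ such that, with $\omega_t(s):=C_1N|\rho(s,t)|^{p-1}$, the following holds. For every $u\ge0$, every Borel set $A$ and all functions $h_t:T\to\R\cup\{+\infty\}$,
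$$
\P\{\M^0\in A,\ H^u\le h_{t^0}\}\ \ge\ \P\{\M\in A\}\,\min_{t\in T}\P\{H+e^{-u}\omega_t\le h_t\}-2e^{-N}.
$$
\end{theo}

\subsubsection*{Proof of Theorem \ref{tdom}}
Fix $t$. For $s\in T$ write $x=\rho(s,t)$ and define, with $g=g^0$,
\begin{equation}\label{Lt}
L_t(s):=m\sum_j\sqrt{a_j}\,\big\langle g_j,\ jx^{j-1}\,t^{\otimes(j-1)}\otimes s-(j-1)x^j\,t^{\otimes j}\big\rangle .
\end{equation}
Then $|L_t(s)|\le Cm|x|^{p-1}\Gamma$. We choose $C_1$ so that $|L_t|\le\omega_t/2$ for all $t$ when $\Gamma\le C_0m$.

Put $\widehat H:=H^u-e^{-u}L_t$. For $s'\in T$, with $y=\rho(s,s')$ and $q=\rho(t,s')$, we have
\begin{equation}\label{cov}
\Cov\big(\widehat H(s),H^0(s')\big)=e^{-u}N\big[\xi(y)-\xi(xq)-\xi'(xq)(y-xq)\big].
\end{equation}
This is non-negative since $\xi$ is convex, and it vanishes for $s'=t$. So $\widehat H$ is independent of $H^0(t)$, and the covariances (\ref{cov}) are unchanged by conditioning on $H^0(t)$. Given $H^0(t)=z$, the event $\{t^0=t\}$ is $\{H^0\le z\}$. Applying G1 and integrating over $z\in A$, we get
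$$
\P\{t^0=t,\ \M^0\in A,\ \widehat H\le h\}\ge\P\{t^0=t,\ \M^0\in A\}\,\P\{\widehat H\le h\},
$$
where we take $h=h_t-e^{-u}\omega_t/2$. When $\Gamma\le C_0m$, the inequality $\widehat H\le h$ implies $H^u\le h_t$, and it is implied by $H^u+e^{-u}\omega_t\le h_t$. Sum over $t$ and use (\ref{gamma}).\fin

Since $p-1>2\gamma$, we can fix $\e_0\in(0,1/4]$ and $u_0>0$ such that
$$
C_1\e_0^{\,p-1-2\gamma}\le c_0/2,\qquad C_1e^{-u_0}\le c_0/2 .
$$

\begin{cor}\label{cgap}
For each $\e\in(0,\e_0)$ there are $\delta,\delta'>0$ such that, for large $N$ and every $u\ge0$, the following holds with probability at least $1-e^{-\delta'N}$. No point $s$ with $H^u(s)>(1-\delta)N$ satisfies $\e\le|\rho(s,t^0)|\le\e_0$. If $u\ge u_0$, no such point satisfies $|\rho(s,t^0)|\ge\e$.
\end{cor}

\subsubsection*{Proof}
Let $\delta=c_0\e^{2\gamma}/6$. Take $h_t=(1-\delta)N$ on the points whose overlap with $t$ lies in the forbidden range, and $h_t=+\infty$ elsewhere. On those points, (\ref{spike}) gives $H+e^{-u}\omega_t\le\M+\zeta_t-3\delta N$. The probability that $\M+\zeta_t>(1+2\delta)N$ is exponentially small. Apply Theorem \ref{tdom} with $A=\R$.\fin

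\section{The order of the fluctuations}

We first show that the position of the maximum is forgotten in a time of order $1/N$.

\begin{prop}\label{pchaos}
Let $\chi(k):=\E\big(\rho(t^0,t^{k/N})^p\big)$. Then $\lim_{k\to\infty}\limsup\chi(k)=0$.
\end{prop}

\subsubsection*{Proof}
Put $\phi(g):=(t^*)^{\otimes p}$ and let $Q_u$ be the Ornstein--Uhlenbeck semigroup. Then $\chi(k)=\E\langle\phi,Q_{k/N}\phi\rangle$ is non-increasing in $k$. If the statement fails, we pass to a subsequence along which $\chi(k)\to\bar\chi(k)$ for every integer $k$, with $\bar\chi(k)\downarrow2\eta>0$ as $k\to\infty$. Fix $\e\le\e_0/2$ such that $\theta:=\e^p<\eta/2$, and take $\delta,\delta'$ from Corollary \ref{cgap}.

We shall construct a stable substitute for $\phi$ and use it to cross the forbidden range of overlaps. For an integer $k$, let
$$
f:=Q_{2k/N}\phi,\qquad f_1:=Q_{k/N}\phi,\qquad R(g)^2:=\E\big(\|f_1(g^{k/N})-f(g)\|^2\,\big|\,g^0=g\big).
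$$
For every integer $\ell$,
\begin{equation}\label{plateau}
\E(R^2)=\chi(2k)-\chi(4k),\qquad\E\|f(g^0)-f(g^{\ell/N})\|^2=2\big(\chi(4k)-\chi(4k+\ell)\big).
\end{equation}
The limits of both quantities are small when $k$ is large, uniformly in $\ell$.\medskip

{\bf Step 1.} We claim that, for large $N$, every $h>0$ and every unit $p$-tensor $v$,
\begin{equation}\label{pure}
\E\big(|\langle\phi(g^{2k/N})-f(g),v\rangle|\,\big|\,g^0=g\big)\le C/h+Ce^{2h^2}R(g).
\end{equation}
Let $\alpha=e^{-2k/N}$, $\varsigma=(1-\alpha^2)^{1/2}$, and $\Psi(z):=\M(\alpha g+\varsigma z)/(m\varsigma)$, where $z$ is standard Gaussian. This function is convex and $1$-Lipschitz, and $\partial_v\Psi(z)=\sqrt{a_p}\,\langle\phi(\alpha g+\varsigma z),v\rangle$. The quotients $W_\pm:=\pm(\Psi(z\pm hv)-\Psi(z))/h$ satisfy
$$
\partial_v\Psi(z-hv)\le W_-\le\partial_v\Psi(z)\le W_+\le\partial_v\Psi(z+hv).
$$
They are $2/h$-Lipschitz, so that $\E|W_\pm-\E W_\pm|\le2/h$. Moreover,
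$$
\E\,\partial_v\Psi(z\pm hv)=\sqrt{a_p}\,\langle f(g\pm h\varsigma v/\alpha),v\rangle .
$$
In the Gaussian integral $f=Q_{k/N}f_1$, the displacement $h\varsigma v/\alpha$ of $g$ amounts to a shift of norm $h(1+1/\alpha)^{1/2}\le2h$. By G2, $\|f(g\pm h\varsigma v/\alpha)-f(g)\|\le e^{2h^2}R(g)$. These facts together prove (\ref{pure}).\medskip

{\bf Step 2.} Call $g$ \emph{good} if
\begin{itemize}
\item[(i)] $\langle f(g),\phi(g)\rangle\ge\eta$;
\item[(ii)] for every unit $v$ there is $s\in T$ with $H(s)>(1-\delta)N$ and $|\langle s^{\otimes p}-f(g),v\rangle|\le\theta$.
\end{itemize}
Condition (ii) holds as soon as the right-hand side of (\ref{pure}) is at most $\theta/4$ and $\P\{H^0(t^{2k/N})>(1-\delta)N\,|\,g^0=g\}\ge1/2$. By (\ref{depth}), the last requirement has probability tending to one.

Using (\ref{plateau}), choose $h$ and then $k$ so that, for each $\ell$ and large $N$, the two events ``(ii) fails'' and $\{\|f(g^0)-f(g^{\ell/N})\|>\theta\}$ have probability at most $\eta^2/24$. The variable in (i) is at most $1$ and has mean $\chi(2k)$, so (i) has probability at least $\eta/2$ for large $N$. Since $\E(Y\,Q_uY)\ge(\E Y)^2$ for every function $Y$ of $g$, (i) holds at both times $0$ and $\ell/N$ with probability at least $\eta^2/4$.

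Let $w(g,g')$ be the indicator that $g$ and $g'$ are good and $\|f(g)-f(g')\|\le\theta$. We have shown that $\E\,w(g^0,g^{\ell/N})\ge\eta^2/8$.\medskip

{\bf Step 3.} Let $I$ be the smallest even integer larger than $u_0N/\ell$, and $u_i:=i\ell/N$ for $1\le i\le I$. By reversibility, the operator
$$
AY(g):=\E\big(w(g,g^{\ell/N})\,Y(g^{\ell/N})\,|\,g^0=g\big)
$$
is self-adjoint. Jensen's inequality for its spectral measure gives
$$
\P\big\{w(g^{(i-1)\ell/N},g^{u_i})=1\mbox{ for }1\le i\le I\big\}=\langle1,A^I1\rangle\ge\langle1,A1\rangle^I\ge(\eta^2/8)^I .
$$
On this event apply (ii) at the times $0,u_1,\dots,u_I$, with $v=(t^0)^{\otimes p}$. We obtain points $s_0,\dots,s_I$, each higher than $(1-\delta)N$ for the field at its time. The numbers $x_i:=\rho(s_i,t^0)^p$ satisfy $x_0\ge\eta-\theta>\theta$ and $|x_{i+1}-x_i|\le3\theta$. Hence either $x_I\ge\theta$, or some $x_i$ lies in $[\theta,2^p\theta]$. In both cases the event of Corollary \ref{cgap} fails at one of these times. Therefore
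$$
(\eta^2/8)^I\le(I+1)e^{-\delta'N}.
$$
This is false for large $N$ if $\ell>u_0\log(8/\eta^2)/\delta'$.\fin

\begin{theo}\label{tvar}
Let $\mu$ be the median of $\M$.
\begin{itemize}
\item[(a)] The variables $\M-\mu$ are tight, and $c\le m^2\Var(M)\le C$.
\item[(b)] $\displaystyle\lim_{k\to\infty}\limsup\ \sup_x\Var\big(\P\{\M^{k/N}\le x\,|\,H^0\}\big)=0$.
\end{itemize}
\end{theo}

\subsubsection*{Proof of Theorem \ref{tvar}}
Let $\e\le\e_0$ and $\eta:=C_1\e^{p-1-2\gamma}/c_0\le1/2$. On $V_\e(t)$, (\ref{spike}) gives
$$
H+\omega_t\le(1-\eta)H+\eta\big(H+c_0N|\rho(\cdot,t)|^{2\gamma}\big)\le\M+\eta\zeta_t .
$$
Since $\F$ is Lipschitz, $\P\{\M+\eta\zeta_t\le z\}\ge\F(z)-C\sqrt\eta$. Apply Theorem \ref{tdom} with $u=k/N$, $A=(x,\infty)$, $h_t=z$ on $V_\e(t)$ and $h_t=+\infty$ elsewhere. The point $t^u$ lies in $V_\e(t^0)$ except with probability $\chi(k)/\e^p$. Hence
\begin{equation}\label{indep}
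\P\{\M^0>x,\ \M^{k/N}\le z\}\ge(1-\F(x))\F(z)-e(k),
\end{equation}
where $e(k):=\inf_\e[C\sqrt\eta+\chi(k)/\e^p]+2e^{-N}$. By Proposition \ref{pchaos}, $\lim_k\limsup e(k)=0$.

Taking $x=z+y$ and using (\ref{depth}), we obtain $(1-\F(z+y))\F(z)\le2k/y+e(k)$. The choices $z=\mu$ and $z=\mu-y$ prove tightness.

By (\ref{net}), Lemma \ref{llc} and G6, $\Var(mM)$ is bounded along the sequence. The bound depends only on $\xi,\gamma,K$, because the sequence is arbitrary and $\Var(M)\le1$. The lower bound follows from the Lipschitz property of $\F$.

Finally, by reversibility the variance in (b) equals $\P\{\M^0\le x,\M^{2k/N}\le x\}-\F(x)^2$. By (\ref{indep}) with $z=x$, this is at most $e(2k)$.\fin

\section{The geometry of the highest points}

Let $\e_1:=\e_0/2$. This section is devoted to the following result.

\begin{theo}\label{tclus}
Let $y>0$ and $0<\e<\e_1$. With probability tending to one, $T_y$ splits into classes such that two points of the same class have overlap larger than $\e_1$, and two points of different classes have overlap smaller than $\e$.
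\end{theo}

Let $\tau$ be the point where $H$ attains its maximum on $V_{\e_0}(t^*)$. By Proposition \ref{pchaos} and (\ref{depth}), $D(\tau)$ is tight. By Corollary \ref{cgap} with $u=0$, it follows that $\rho(t^*,\tau)\to0$ in probability.

We shall show that no high point is correlated with both $t^*$ and $\tau$. The reason is that all such points can be lowered at no cost in probability. That cost is governed by
$$
\kappa(t,s):=\langle g_p,t^{\otimes(p-2)}\otimes s^{\otimes2}\rangle .
$$

\begin{lem}\label{lkappa}
$\liminf\ \E\big(\kappa(t^*,\tau)\big)/m\ge0$.
\end{lem}

\subsubsection*{Proof}
Fix $0<\e<\e_0$ and $0<\lambda<1$, and consider the convex functions
$$
\Psi_t(g):=\max_{s\in V_\e(t)}\big[H(s)-\lambda m\,\kappa(t,s)\big].
$$
We have $|H|\le Cm\Gamma$ and $|\kappa|\le\Gamma$. Also $\P\{\tau\in V_\e(t^*)\}\to1$ and $H(\tau)/N\to1$ in probability. So, by (\ref{gamma}),
\begin{equation}\label{low}
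\E\,\Psi_{t^*}(g)\ge N-\lambda m\,\E\big(\kappa(t^*,\tau)\big)-o(N).
\end{equation}

We bound the left-hand side by means of G4. Fix $t$, and let a bar denote conditional expectation given $\{t^*=t\}$. This event is a polyhedral cone with inward normals $\Phi(t)-\Phi(s')$. The divergence theorem gives
$$
\bar g=\sum_{s'\in T}\nu(s')\big(\Phi(t)-\Phi(s')\big),\qquad\nu\ge0 .
$$
By (\ref{cov}) with $u=0$, $\bar H(s)\le\bar L_t(s)\le Cm\e\bar\Gamma$ for $s\in V_\e(t)$.

Let $s^\circ:=s-\rho(s,t)t$ and $B:=\sum_{s'}\nu(s')\,s'^\circ\otimes s'^\circ$, viewed as a positive semidefinite matrix. Then
$$
\tr B=\sum_{s'}\nu(s')\big(1-\rho(s',t)^2\big)\le\sum_{s'}\nu(s')\big(1-r(s',t)\big)=\bar X(t)\le C\bar\Gamma .
$$
For $s\in V_\e(t)$, replacing $s$ by $s^\circ$ changes $\kappa(t,s)$ by at most $3\e\Gamma$. Hence
$$
-\bar\kappa(t,s)\le3\e\bar\Gamma+\sqrt{a_p}\sum_{s'}\nu(s')\rho(s',t)^{p-2}\langle s',s^\circ\rangle^2\le3\e\bar\Gamma+\langle s,Bs\rangle .
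$$
Therefore G4 yields $\bar\Psi_t\le Cm\e\bar\Gamma+(I_1+I_2)/2$, where the expectations
$$
I_1:=\E\max_{s\in V_\e(t)}\big[H(s)+2\lambda m|\kappa(t,s)|\big],\qquad
I_2:=\E\max_{s\in T}\big[H(s)+2\lambda m\langle s,Bs\rangle\big]
$$
are unconditional.

To bound $I_1$, replace the projection of $g_p$ on the space of tensors $t^{\otimes(p-2)}\otimes(\cdot)$ by an independent copy, and denote the resulting objects by $H',D',\Gamma'$. The field $H'$ has the law of $H$ and is independent of $\kappa(t,\cdot)$. On $V_\e(t)$ we have $|H-H'|\le m\e(\Gamma+\Gamma')$. Lemma \ref{lsmall}, applied to $H'$ and a constant multiple of $\kappa(t,\cdot)$, gives $2\lambda m|\kappa(t,s)|\le D'(s)+C\lambda^2N+CmZ$. So
$$
I_1\le N+C(\e+\lambda^2)N+Cm .
$$

To bound $I_2$, put $y=\sqrt\lambda\,N$. Let $\bs$ maximize $\langle s,Bs\rangle$ on $T_y$, and let $\bs'$ be an independent copy of $\bs$. By (\ref{spike}) with $t=\bs'$, we have $\E|\rho(\bs,\bs')|^{2\gamma}\le C(\sqrt\lambda+1/N)$. By the Cauchy--Schwarz inequality for matrices,
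$$
\E\langle\bs,B\bs\rangle\le\tr B\,\big(\E\rho(\bs,\bs')^2\big)^{1/2}\le C\bar\Gamma\big(\lambda^{1/(4\gamma)}+o(1)\big).
$$
Outside $T_y$, the bracket in $I_2$ exceeds $\M$ by at most $(2\lambda m\,\tr B-y)^+\le C\lambda^{3/2}\bar\Gamma^2$. Thus
$$
I_2\le N+C\lambda m\bar\Gamma\big(\lambda^{1/(4\gamma)}+o(1)\big)+C\lambda^{3/2}\bar\Gamma^2 .
$$
Average these bounds over $t=t^*$, use (\ref{gamma}), and compare with (\ref{low}). We obtain
$$
\limsup\ -\E\big(\kappa(t^*,\tau)\big)/m\le C\big(\e/\lambda+\lambda^{1/(4\gamma)}\big).
$$
Let $\e\to0$ and then $\lambda\to0$.\fin

\begin{lem}\label{lmid}
For all $y,\e>0$, the probability that some point of $T_y$ has overlap at least $\e$ with both $t^*$ and $\tau$ tends to zero.
\end{lem}

\subsubsection*{Proof}
Put $q:=\rho(t^*,\tau)$ and $v:=(t^*-q\tau)^{\otimes(p-2)}\otimes(\tau-qt^*)^{\otimes2}$, so that $\|v\|\le1$. For $\ell>0$, let $\Theta$ be the map which replaces $g_p$ by $g_p-\ell v/m$. It lowers $H(s)$ by
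$$
\ell\sqrt{a_p}\ \langle s,t^*-q\tau\rangle^{p-2}\langle s,\tau-qt^*\rangle^2 .
$$
This quantity is non-negative and vanishes at $t^*$ and at $\tau$. So $\Theta$ preserves $\M$, $t^*$ and $\tau$. It is a translation on each set where $(t^*,\tau)$ is constant, and it maps this set into itself. In particular, it is injective.

Let $E:=\{|q|\le\e/2\}$ and choose $\ell$ such that $\ell\sqrt{a_p}(\e/2)^p>y$. On $\Theta(E)$, every point having overlap at least $\e$ with both $t^*$ and $\tau$ has depth larger than $y$. By a change of variables,
$$
\P(\Theta(E))=\E\Big(1_E\exp\Big[\frac\ell m\langle g_p,v\rangle-\frac{\ell^2\|v\|^2}{2N}\Big]\Big)
\ge\E\Big(1_E\Big[1+\frac\ell m\langle g_p,v\rangle-\frac{\ell^2}{2N}\Big]\Big).
$$
Now $|\langle g_p,v\rangle-\kappa(t^*,\tau)|\le2^p|q|\Gamma$, and $q\to0$ in probability. By (\ref{gamma}) and Lemma \ref{lkappa}, $\P(\Theta(E))\to1$.\fin

\subsubsection*{Proof of Theorem \ref{tclus}}
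We may assume that $\e$ is small. It suffices to show that each of the following events has probability tending to zero:
\begin{itemize}
\item[$E_1$:] some $s,s'\in T_y$ have overlap in $[\e,\e_1]$;
\item[$E_2$:] some $s,s'\in T_y$ have overlap at most $\e$, and some $s''\in T_y$ has overlap at least $\e_1$ with both.
\end{itemize}
We reduce them to Corollary \ref{cgap} and Lemma \ref{lmid} by raising $s$ and $s'$.

Let $\widetilde X$ be an independent copy of $X$. By Lemma \ref{lsmall}, $|\widetilde X|\le D/2+Z$ with $Z$ tight. Fix $z$ and put $E_0:=\{\P\{Z\le z\,|\,H\}\ge1/2\}$. The probability of $E_0$ is as close to one as we wish when $z$ is large.

Let $C':=2z+3y/2$. Consider $H':=H+\widetilde X+h$, where $0\le h\le3\lambda$, and let $t',\tau'$ be the points $t^*,\tau$ of this field. If $Z\le z$, two facts hold:
\begin{itemize}
\item every point of $T_y$ has depth at most $C'+3\lambda$ for $H'$;
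\item if $x$ maximizes $H'$ on a set containing a point $s\in T_y$, then $h(x)\ge h(s)-C'$.
\end{itemize}

On $E_1$, take $h=\lambda r(\cdot,s)$ with $\lambda=8C'/\e^2$. Then $\dd(t',s)\le\e/2$. By (\ref{lip}), $s'$ is a point of bounded depth for $H'$ whose overlap with $t'$ lies in $[\e/2,\e_0]$.

On $E_2$, take $h=\lambda(2r(\cdot,s)+r(\cdot,s'))$ with $\lambda=C'/\e$. For every $x$ we have $\rho(x,s)^2+\rho(x,s')^2\le1+\e$, and so $h(x)/\lambda\le1+\e+\rho(x,s)^2$. Since $h(s)\ge2\lambda$, we get $\rho(t',s)^2\ge1-2\e$. For small $\e$, it follows that $s'\in V_{\e_0}(t')$ and that $|\rho(x,s)|\le1/2$ on $V_{\e_0}(t')$. On this set, since $r\le\rho^4$,
$$
h(x)/\lambda\le\tfrac12\rho(x,s)^2+\rho(x,s')^2\le\tfrac12\big(1+\e+\rho(x,s')^2\big).
$$
Since $h(s')\ge\lambda$, we get $\rho(\tau',s')^2\ge1-3\e$. So, for small $\e$, the point $s''$ has bounded depth for $H'$ and overlap at least $\e_1/2$ with both $t'$ and $\tau'$.

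In both cases, $h$ is determined by $H$ and is a Cameron--Martin shift of $\widetilde X$ of norm at most $3\lambda$. By G2, on $E_i\cap E_0$ the field $H+\widetilde X$ has the property just found with conditional probability at least $e^{-9\lambda^2}/4$. But $H+\widetilde X$ has the law of $(1+1/N)^{1/2}H$. By Corollary \ref{cgap} in the first case, and Lemma \ref{lmid} in the second, the property has probability tending to zero. Hence $\P(E_i\cap E_0)\to0$. Let $z\to\infty$.\fin

\section{Asymptotics as $m\to+\infty$}

We say that $t\in S$ is a \emph{peak} if $X(t)\ge X(s)$ for every $s\in S$ having overlap larger than $\e_1/2$ with $t$. Recall that $b=\sqrt{6\Var(M)}/\pi$ and $a=m-\gamma_Eb$.

\begin{theo}\label{tmain}
Consider a sequence of fields satisfying A1--A3 with fixed $\xi,\gamma,K$, and such that $m\to\infty$. Then:
\begin{itemize}
\item[(a)] $c\le m^2\Var(M)\le C$;
\item[(b)] $\sup_x|\,b\,p_M(a+bx)-e^{-x}\exp(-e^{-x})|\to0$;
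\item[(c)] the set of values taken by $(X-a)/b$ at the peaks converges in law, on each half-line $(z,+\infty)$, to a Poisson process with intensity $e^{-x}dx$.
\end{itemize}
\end{theo}

\subsubsection*{Proof of Theorem \ref{tmain}}
Part (a) is in Theorem \ref{tvar}. For (b) and (c), it suffices to find in each subsequence a further subsequence along which they hold. So we may assume that $\M-\mu$ converges in law. The limiting distribution function $F$ is continuous, since $\F$ is Lipschitz. Put $x_0:=\inf\{x:F(x)>0\}$ and $\Lambda(x):=-\log F(x)$ for $x>x_0$.\medskip

{\bf Step 1: the maxima of the classes.} Fix $k$ and $y$, and let $u=k/N$. On the whole of $S$ write
$$
H^u=e^{-u}H^0+\varsigma\widetilde X,\qquad\varsigma^2=N(1-e^{-2u})\to2k,
$$
where $\widetilde X$ is an independent copy of $X$. Let $\P_0$ denote probability given $H^0$.

Let $\mathcal C_1,\dots,\mathcal C_J$ be the classes given by Theorem \ref{tclus} for the field $H^0$. We put $J=0$ when its conclusion fails. By Sudakov's minoration and (\ref{width}), $J$ is tight. The largest overlap $\e'$ between different classes tends to zero in probability. Define
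$$
Y_i:=\max_{\mathcal C_i}H^u-\mu,\qquad P_i(x):=\P_0\{Y_i>x\}.
$$
By Lemma \ref{lsmall}, for large $N$ and with $D$ the depth for $H^0$,
$$
H^u\le(\M^0)^+-D/2+\sqrt{2k}\,(C\sqrt D+Z).
$$
So for each $x$,
\begin{equation}\label{cover}
\lim_{y\to\infty}\limsup\ \P\{H^u(s)>\mu+x\mbox{ for some }s\in T\mbox{ outside the classes}\}=0 .
\end{equation}

Choose $s_i\in\mathcal C_i$. On $\mathcal C_i$ we have $r(s,s_i)\ge c_1:=\min(\xi(\e_1),\xi(-\e_1))>0$. Condition on $H^0$ and on the residual of the regression of $\widetilde X$ on $\widetilde X(s_i)$. Then $Y_i$ is a convex function of the standard normal variable $\widetilde X(s_i)$, with slopes at least $c_1\varsigma$. Its inverse $\vartheta$ is concave and $(c_1\varsigma)^{-1}$-Lipschitz. In particular, $Y_i$ has a density bounded by $(c_1\varsigma)^{-1}$.

Let $\Pi$ be the standard normal tail. It is decreasing, and $e^{v^2/2}\Pi(v)$ is log-convex, being a Laplace transform. Therefore
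$$
\Pi(\vartheta(x))^2\le e^{h^2/(c_1\varsigma)^2}\,\Pi(\vartheta(x-h))\,\Pi(\vartheta(x+h)).
$$
By the Cauchy--Schwarz inequality, this is preserved under expectations and sums. So $\widehat\Lambda(x):=\sum_iP_i(x)$ satisfies
\begin{equation}\label{lconvex}
\widehat\Lambda(x)^2\le e^{h^2/(c_1\varsigma)^2}\,\widehat\Lambda(x-h)\,\widehat\Lambda(x+h).
\end{equation}

{\bf Step 2: independence.} Let $\Delta$ be the supremum, over intervals $A_1,\dots,A_J$, of
$$
\Big|\P_0\{Y_i\in A_i\mbox{ for all }i\}-\prod_i\P_0\{Y_i\in A_i\}\Big| .
$$
Replace each indicator by a smooth function with derivative bounded by $C/\delta$. By the density bound, this costs at most $CJ\delta/\varsigma$.

Next, interpolate linearly between the covariance of $\widetilde X$ and the one in which different classes are independent. Only covariances between different classes vary, and they are at most $\e'$. The partial derivatives of each $Y_i$ with respect to the values of $H^u$ are non-negative and have sum one. So Gaussian integration by parts, after smoothing the maxima, bounds the change by $CJ^2\varsigma^2\e'/\delta^2$.

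Thus $\Delta\le C(J\delta/\varsigma+J^2\varsigma^2\e'/\delta^2)$ for every $\delta>0$. Since $J$ is tight, $\ell^J\Delta\to0$ in probability for every integer $\ell$.\medskip

{\bf Step 3: the Poisson limit.} By a diagonal argument, we now let $k$ and $y$ tend to infinity slowly along the sequence, in such a way that:
\begin{itemize}
\item $\varsigma\to\infty$, $\chi(2k)\to0$, and the probability in (\ref{cover}) tends to zero for each $x$;
\item $\e'\to0$ and $\ell^J\Delta\to0$ in probability, for each $\ell$;
\item $\P_0\{\M^u\le\mu+x\}\to F(x)$ in probability, for each $x$.
\end{itemize}
The last point is Theorem \ref{tvar}(b). It follows that $\prod_i(1-P_i(x))\to F(x)$ in probability.

Let $x>x_0$. Uniformly in $i$, and up to an error tending to zero in probability,
$$
\P_0\{t^u\in\mathcal C_i\}\ge P_i(x)\prod_{j\ne i}(1-P_j(x))\ge P_i(x)F(x).
$$
On the other hand, two conditionally independent copies of $t^u$ have the law of $(t^0,t^{2u})$, so that
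$$
\E\sum_i\P_0\{t^u\in\mathcal C_i\}^2\le\chi(2k)/\e_1^p\to0 .
$$
Hence $\max_iP_i(x)\to0$ and $\widehat\Lambda(x)\to\Lambda(x)$ in probability.

Cut the line into $\ell$ intervals and record which one contains each $Y_i$. Under $\P_0$, the law of this record is within $\ell^J\Delta$, in total variation, of the product of its marginals. The Poisson limit theorem for independent rare events then applies. For each $z>x_0$, the $Y_i$ larger than $z$ converge in law to a Poisson process whose mean number of points above $x$ is $\Lambda(x)$.

By (\ref{net}) and (\ref{lip}), the classes extend through $\pi$ to the points of $S$ where $H^u>\mu+z$. With probability tending to one, overlaps are larger than $\e_1/2$ inside an extended class and smaller than $\e_1/2$ between two of them. The peak values of $H^u-\mu$ above $z$ are then the maxima of the extended classes. These differ from the $Y_i$ by $o(1)$, so they have the same Poisson limit.\medskip

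{\bf Step 4: the intensity.} Letting $\varsigma\to\infty$ in (\ref{lconvex}), we see that $\Lambda$ is log-convex on $(x_0,\infty)$. It is continuous and positive near $x_0$, so it is positive on the whole interval.

Now apply Lemma \ref{llc} to the field $H^u/m$, with $\e=\e_1/2$ and with $\beta$ so large that $\max_SH^u-H^u(\bt_\beta)\to0$ in probability. For $x>z>x_0$, consider the event
$$
H^u(\bt_\beta)>\mu+x,\qquad H^u(s)\le\mu+z\ \mbox{ whenever }|\rho(s,\bt_\beta)|\le\e_1/2 .
$$
Up to a probability tending to zero, it says that exactly one class has its maximum above $\mu+z$, and that this maximum is above $\mu+x$. By Step 3, its probability tends to $\Lambda(x)e^{-\Lambda(z)}$. So $\Lambda$ is log-concave on $(z,\infty)$ for every $z>x_0$.

Therefore $\log\Lambda$ is affine on $(x_0,\infty)$. Since $\Lambda(x)\to\infty$ as $x\downarrow x_0$, we must have $x_0=-\infty$, and
$$
\Lambda(x)=\exp\big(-(x-a')/b'\big)
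$$
for some $a'\in\R$ and $b'>0$.

By Lemma \ref{llc} and G6, the density of $mM-\mu$ converges uniformly to the density of $F$, and its moments converge. In particular $mb\to b'$ and $ma-\mu\to a'$. This proves (b), and (c) follows from Step 3.\fin

{\bf Remark.} The limit density is the intensity of the peaks multiplied by the limit distribution function. In this sense Theorem \ref{tmain} resolves the implicit formula of \cite{AW} in the limit: the part of the event $\{M\le x\}$ which concerns distant points contributes the factor $\P\{M\le x\}$.

\begin{cor}\label{cberman}
Consider a sequence of centered, continuous, $G$-invariant Gaussian fields with variance one on spaces satisfying A1, with $m\to\infty$. Assume (\ref{berman}) with fixed $c,C$ and $0<\alpha<1$. If the covariances are infinitely divisible, then (\ref{main}) holds. It is enough that $r=\rho^p$ for a continuous invariant covariance $\rho$ and a fixed even $p>3/(1-\alpha)$.
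\end{cor}

\subsubsection*{Proof}
Take $\xi(x)=x^p$ and apply Lemma \ref{lhyp}(a) with $\theta=\alpha p/2$.\fin

\section{Examples}

1) Let $X$ be the isotropic field on $\R^d$, $d\ge2$, with covariance $\exp(-\|s-t\|^\nu)$, where $0<\nu\le2$ is fixed. Let $S$ be the sphere of radius $L$, and put $\ell:=(\sqrt2L)^\nu$. If $R$ is the cosine of the angle between $s$ and $t$, then $r=\exp(-\ell(1-R)^{\nu/2})$. This covariance is infinitely divisible. We show that, for each $\eta>0$:
\begin{itemize}
\item (\ref{main}) holds if $\ell\to\infty$ and $\ell\ge(1+\eta)\log d$, whether or not $d$ is bounded;
\item (\ref{main}) fails if $d\to\infty$ and $1\le\ell\le(1-\eta)\log d$.
\end{itemize}
In the first case, Dudley's bound gives $m^2\le Cd\log\ell$, and Sudakov's minoration gives $m\to\infty$. Choose $\alpha<1$ and $\delta>0$ such that $\alpha(1-\delta)(1+\eta)>1$, and split the integral (\ref{berman}) into three parts.
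\begin{itemize}
\item On $\{R\le\delta\}$, $m^2r^\alpha$ is bounded.
\item On $\{\delta<R\le1-\ell^{-1/\nu}\}$, we have $r\le e^{-\sqrt\ell}$, so $m^2r^\alpha\le Cd$. This set has measure at most $e^{-d\delta^2/2}$.
\item The remaining cap has measure at most $(2\ell^{-1/\nu})^{(d-1)/2}$, and the integrand is at most $\ell^{\,cCd}$.
\end{itemize}
So (\ref{berman}) holds for small $c$.

In the second case, the average $X_0$ of $X$ over $S$ is independent of $X-X_0$. Hence $\Var(M)\ge\Var(X_0)\ge e^{-\ell}/2$. Since $m^2\ge cd$ by Sudakov's minoration, $m^2\Var(M)\to\infty$.\medskip

2) Let $S$ be the unit sphere of $\R^d$ and $r(s,t)=\xi(\langle s,t\rangle)$, with $\xi$ as in A2. Then $\sqrt d\,M$ is the ground state energy of the spherical mixed spin glass with mixture $\xi$. The Sudakov--Fernique inequality and Sudakov's minoration give $cd\le m^2\le\xi'(1)d$, and Lemma \ref{lhyp}(b) applies. So, as $d\to\infty$, the ground state energy has a variance bounded above and below, and it is asymptotically Gumbel.

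This includes every finite mixture of even degrees at least $4$. Nothing is assumed about the Parisi measure, whereas mixtures without a quadratic term can have more than one step of replica symmetry breaking \cite{AZ}. Mixtures with a cubic term are not covered. For the pure models the result is due to Subag and Zeitouni \cite{SZ}, who also compute the normalizing constants.\medskip

3) The conclusion of Example 2 extends to matrix parameters of any rank. For $1\le k\le d$, let $S$ be the set of $d\times k$ matrices with $t^Tt=I_k/k$, and $\rho(s,t)=\tr(s^Tt)$. Then $m^2\le\xi'(1)dk$, and $m\to\infty$ as $d\to\infty$.

Realize $\sqrt k\,\bt$ as the polar factor of a standard Gaussian matrix $Z$. Then $\E(Z\,|\,\bt)=c_{d,k}\bt$, where $\sqrt k\,c_{d,k}$ is the mean of the sum of the singular values of $Z$. So $c_{d,k}\ge c\sqrt{dk}$, and Jensen's inequality gives the condition of Lemma \ref{lhyp}(b). Theorem \ref{tmain} therefore holds uniformly in $k$, up to the case of the orthogonal group.\medskip

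4) The exponent $\alpha=1$ cannot be allowed in Corollary \ref{cberman}. Take $n$ standard normal variables with common correlation $1/\log n$. This covariance is infinitely divisible, $m^2\le2\log n$, and (\ref{berman}) holds with $\alpha=1$ and $c=1/2$. The limit law is the convolution of a Gumbel law and a non-degenerate normal law, as in \cite{MY}.\medskip

5) The existence of a root cannot be dropped. On $\{1,\dots,n\}^2$, let $X(i,j)=(Y_i+Y'_j)/\sqrt2$, with independent standard normal variables $Y_i,Y'_j$. Then $m^2\le4\log n$, and (\ref{berman}) holds for every $\alpha>0$ with $c=1/4$. The limit is the sum of two independent Gumbel variables, which is not Gumbel. Here Theorem \ref{tclus} fails: if $(i,j)$ and $(i',j')$ are high and uncorrelated, then $(i,j')$ is high and correlated with both.\medskip

6) A square root is not enough. On the unit sphere of $\R^d$, the covariance $r=\langle s,t\rangle^2$ satisfies the two inequalities of A3 with $\gamma=1$. But $M$ is the largest eigenvalue of a GOE matrix, and the limit is the Tracy--Widom law.

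\begin{thebibliography}{99}

\bibitem{ABA} Auffinger, A. and Ben Arous, G. (2013). Complexity of random smooth functions on the high-dimensional sphere. \emph{Ann. Probab.} 41.

\bibitem{AZ} Auffinger, A. and Zeng, Q. (2019). Existence of two-step replica symmetry breaking for the spherical mixed $p$-spin glass at zero temperature. \emph{Comm. Math. Phys.} 370.

\bibitem{AW} Aza\"{\i}s, J.-M. and Wschebor, M. (2008). A general expression for the distribution of the maximum of a Gaussian field and the approximation of the tail. \emph{Stochastic Process. Appl.} 118. arXiv:math/0607041.

\bibitem{berman} Berman, S. M. (1964). Limit theorems for the maximum term in stationary sequences. \emph{Ann. Math. Statist.} 35.

\bibitem{BL} Biskup, M. and Louidor, O. (2016). Extreme local extrema of two-dimensional discrete Gaussian free field. \emph{Comm. Math. Phys.} 345.

\bibitem{borell} Borell, C. (1974). Convex measures on locally convex spaces. \emph{Ark. Mat.} 12.

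\bibitem{chatterjee} Chatterjee, S. (2014). \emph{Superconcentration and Related Topics}. Springer.

\bibitem{CGKLM} Chen, H.-B., Guionnet, A., Ko, J., Lacroix-A-Chez-Toine, B. and Mourrat, J.-C. (2026). One-sided large deviations for the ground-state energy of spin glasses. arXiv:2603.06368.

\bibitem{CGPR} Chen, W.-K., Gamarnik, D., Panchenko, D. and Rahman, M. (2019). Suboptimality of local algorithms for a class of max-cut problems. \emph{Ann. Probab.} 47.

\bibitem{CS} Chen, W.-K. and Sen, A. (2017). Parisi formula, disorder chaos and fluctuation for the ground state energy in the spherical mixed $p$-spin models. \emph{Comm. Math. Phys.} 350.

\bibitem{CCK} Chernozhukov, V., Chetverikov, D. and Kato, K. (2015). Comparison and anti-concentration bounds for maxima of Gaussian random vectors. \emph{Probab. Theory Related Fields} 162.

\bibitem{CuS} Cule, M. and Samworth, R. (2010). Theoretical properties of the log-concave maximum likelihood estimator of a multidimensional density. \emph{Electron. J. Stat.} 4.

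\bibitem{DEZ} Ding, J., Eldan, R. and Zhai, A. (2015). On multiple peaks and moderate deviations for the supremum of a Gaussian field. \emph{Ann. Probab.} 43.

\bibitem{GS} Gamarnik, D. and Sudan, M. (2017). Limits of local algorithms over sparse random graphs. \emph{Ann. Probab.} 45.

\bibitem{harge} Harg\'e, G. (2004). A convex/log-concave correlation inequality for Gaussian measure and an application to abstract Wiener spaces. \emph{Probab. Theory Related Fields} 130.

\bibitem{HS} Huang, B. and Sellke, M. (2025). Strong low degree hardness for stable local optima in spin glasses. arXiv:2501.06427.

\bibitem{LFL} Lacroix-A-Chez-Toine, B., Fyodorov, Y. V. and Le Doussal, P. (2023). Replica-symmetry breaking transitions in the large deviations of the ground-state of a spherical spin-glass. arXiv:2306.11927.

\bibitem{MY} Mittal, Y. and Ylvisaker, D. (1975). Limit distributions for the maxima of stationary Gaussian processes. \emph{Stochastic Process. Appl.} 3.

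\bibitem{panchenko} Panchenko, D. (2013). The Parisi ultrametricity conjecture. \emph{Ann. of Math.} 177.

\bibitem{pickands} Pickands, J. (1969). Asymptotic properties of the maximum in a stationary Gaussian process. \emph{Trans. Amer. Math. Soc.} 145.

\bibitem{piter} Piterbarg, V. I. (1996). \emph{Asymptotic Methods in the Theory of Gaussian Processes and Fields}. American Mathematical Society.

\bibitem{slepian} Slepian, D. (1962). The one-sided barrier problem for Gaussian noise. \emph{Bell System Tech. J.} 41.

\bibitem{SZ} Subag, E. and Zeitouni, O. (2017). The extremal process of critical points of the pure $p$-spin spherical spin glass model. \emph{Probab. Theory Related Fields} 168.

\bibitem{TTA} Taylor, J., Takemura, A. and Adler, R. J. (2005). Validity of the expected Euler characteristic heuristic. \emph{Ann. Probab.} 33.

\bibitem{vershynin} Vershynin, R. (2018). \emph{High-Dimensional Probability}. Cambridge University Press.

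\end{thebibliography}

\end{document}
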